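\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tpp}{\mathrm{pp}}
\newcommand{\tsc}{\mathrm{sc}}
\newcommand{\tac}{\mathrm{ac}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{A Finitely Presented Group with Cayley Graphs\\ of Every Spectral Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely presented metabelian group whose Cayley graphs realize all seven spectral types. Depending on the generating set, the adjacency operator is pure point, purely singular continuous, purely absolutely continuous, or any prescribed mixture of these. The graphs are simple and unweighted. The main step is a generating set for a group of Baumslag type whose adjacency operator splits into one-dimensional random chains, although the underlying lattice is two-dimensional. This also gives finitely presented groups with continuous spectral measures of arbitrarily small Hausdorff dimension.
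\end{abstract}

\section{Introduction}

Let $G$ be a group. By a \emph{generating set} we always mean a finite set $S=S^{-1}$ which generates $G$ and does not contain $1$. The adjacency operator of the Cayley graph acts on $\ell^2(G)$ by
\[
A_S\phi(g)=\sum_{h\in S}\phi(gh).
\]
Let $\mu_S$ be its spectral measure at $\delta_1$. By transitivity, all vertices have this spectral measure. Hence the Lebesgue decomposition of $\mu_S$ determines the spectral type of $A_S$, and with it that of the Laplacian and of the simple random walk. We define the \emph{type} of $\mu_S$ to be the subset of $\{\tpp,\tsc,\tac\}$ recording which of its pure point, singular continuous and absolutely continuous parts are nonzero. There are seven possibilities.

This paper concerns two questions. The first is which types occur for Cayley graphs; see the introductions of \cite{GS,GNP,Bor}. The second, which goes back to Grigorchuk and \.Zuk \cite{GZ}, is how far the type is determined by the group. We show that all seven types occur for a single finitely presented group.

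For $\Z^d$ and for free groups with their standard generators \cite{Ke}, $\mu_S$ is absolutely continuous. For free products of finite cyclic groups it may have atoms as well \cite{CS}. The first infinite Cayley graph with pure point spectrum was found on the lamplighter group $\Z_2\wr\Z$ in \cite{GZ}. Further examples, some of them finitely presented, are given in \cite{BNW,LNW}. Grabowski and Vir\'ag \cite{GV} deduced from a theorem of Martinelli and Micheli \cite{MM} that the lamplighter group also carries a random walk with purely singular continuous spectrum. According to the accounts in \cite{GS,GNP}, this walk gives a large weight to one generator. Grigorchuk and Pittet \cite{GP} proved that the standard unweighted Cayley graph of this group has no eigenvalues. More recently, Bordenave \cite{Bor} obtained a logarithmic modulus of continuity for a large class of Cayley graphs, and Arras \cite{Ar} gave a criterion for absolute continuity on wreath products.

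\subsection{Singular continuous spectrum}

The example of \cite{GV} rests on the fact that the Fourier transform turns a walk on $\Z_2\wr\Z$ into a random Schr\"odinger operator on $\Z$. The lamplighter group is not finitely presented, and it is not even a quotient of a finitely presented solvable group \cite{BS}. Baumslag's construction \cite{Ba} embeds it in a finitely presented metabelian group, but leads to operators on $\Z^2$ with strongly dependent coefficients. To our knowledge, no finitely presented group was known to have a Cayley graph with purely singular continuous spectrum.

\begin{theorem}\label{t:sc}
For every $\varepsilon\in(0,1)$ there are a finitely presented metabelian group $\Gamma$ and a generating set $S$ such that $\mu_S$ has no atoms and is carried by a set of Hausdorff dimension less than $\varepsilon$. In particular, $A_S$ has purely singular continuous spectrum. For another generating set of $\Gamma$, the spectrum is pure point.
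\end{theorem}

\subsection{All types on one group}

The measure in Theorem~\ref{t:sc} also has a positive lower bound on its dimension. This allows us to apply Bourgain's sum-product theorem, in the form given in \cite{OSS}, and to obtain absolutely continuous spectrum on a direct power of $\Gamma$.

\begin{theorem}\label{t:main}
There is a finitely presented metabelian group $G$ such that every nonempty subset of $\{\tpp,\tsc,\tac\}$ is the type of $\mu_S$ for some generating set $S$ of $G$.
\end{theorem}

Any two word metrics on $G$ are bi-Lipschitz equivalent. Thus all seven types occur within one rough isometry class of vertex transitive graphs. The mixed types also answer the question in \cite{GS} whether $\mu_S$ can have singular and absolutely continuous parts at once, for each possible type of the singular part.

Our groups have torsion, which is used throughout, and we have not tried to keep the generating sets small. We also stress that the results concern the measure $\mu_S$ and not the shape of its support.

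In Section~\ref{s:chains} we introduce random chains, which are Jacobi matrices with finite blocks inserted, and state Theorem~\ref{t:chain} on their averaged spectral measures. That theorem is proved in Section~\ref{s:proof}. In Section~\ref{s:groups} we decompose a Cayley graph into random chains and deduce Theorems~\ref{t:sc} and~\ref{t:main}.

\section{Random Chains}\label{s:chains}

Consider the Hilbert space $\bigoplus_{i\in\Z}\C^{d_i}$. We call the summands \emph{cells}, and write $p_i$ and $q_i$ for the first and the last standard basis vector of the $i$-th cell. Inner products are linear in the second argument. Given Hermitian $d_i\times d_i$ matrices $B_i$, the associated \emph{chain} is
\[
H=\bigoplus_i B_i+\sum_i\big(\langle q_i,\cdot\rangle p_{i+1}+\langle p_{i+1},\cdot\rangle q_i\big).
\]
For a finite interval $I\subset\Z$, let $H_I$ be the restriction of $H$ to the cells in $I$. The spectral measure of $H$ at a vector $f$ is denoted by $\nu_f$.

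Let $Q_i(E)$ be the determinant of the matrix obtained from $E-B_i$ by deleting the last row and the first column, with $Q_i=1$ if $d_i=1$. A real zero of $Q_i$ is an energy at which the cell transmits nothing.

Some of the sites with $d_i=1$ will be declared \emph{free}. A \emph{window} is an interval $[21j,21j+20]$, $j\in\Z$, consisting of free sites. We assume that there are infinitely many windows in both directions. Cutting $\Z$ just before each window divides it into finite \emph{sections}. Let $D_i$ be the sum of $d_j^2$ over the section containing $i$.

\begin{definition}\label{d:chain}
Let $\lambda\geq81$, let $C,M$ be positive integers, and let $Z_d\subset\R$, $d\geq1$, be sets with $\#Z_d\leq e^{Cd}$. Consider a chain in which the $d_i$, the set of free sites and the $B_i$ at the other sites are deterministic, while $B_i=V_i$ at the free sites, with $V_i$ independent and identically distributed. We call it an \emph{admissible random chain} if the following hold.
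\begin{itemize}
\item[(i)] $V_i$ takes finitely many values, any two of them are at least $\lambda$ apart, and each has probability at most $1/40$. Moreover, $\|H\|\leq\lambda^3$ for every realization.
\item[(ii)] $|Q_i(E)|\geq e^{-Md_i^2}$ for all $i$ and all $E\in[-\lambda^3,\lambda^3]$.
\item[(iii)] $\sum_{|i|\leq2\ell}D_i^2\leq C\ell$ for all large $\ell$.
\item[(iv)] If $\sum_{i\in I}d_i\leq d$, then the spectrum of $H_I$ lies in $Z_d$ for every realization.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:chain}
Let $H$ be an admissible random chain and let $f$ be a unit vector in the cell at $0$.

(1.) There is $\alpha\in(0,1]$, depending only on $\lambda,C,M$, such that
\[
\sup_J\ |J|^{-\alpha}\,\E\nu_f(J)<\infty,
\]
where $J$ runs over the bounded intervals of positive length.

(2.) There is a Borel set $Z$, depending only on $\lambda$, $C$ and $(Z_d)$, which carries $\E\nu_f$ and has Hausdorff dimension at most $6C^3/\log\lambda$.
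\end{theorem}

\begin{example}
If every site is free, then $H$ is the Anderson model with a finitely valued potential and $\E\nu_f$ is its density of states. In this case H\"older continuity is due to Le Page \cite{LP}. For Bernoulli potentials, singularity at large coupling is due to Carmona, Klein and Martinelli \cite{CKM} and to Martinelli and Micheli \cite{MM}. As in those papers, singularity here comes from a growth rate of solutions that exceeds the entropy.
\end{example}

In our application the cells have unbounded size, and we shall average over uncountably many chains. This is why it matters that $\alpha$ and $Z$ depend only on the data listed in the theorem.

\section{Proof of Theorem \ref{t:chain}}\label{s:proof}

Throughout this section $E\in[-\lambda^3,\lambda^3]$. A \emph{solution} is a sequence $\psi=(\psi_i)$, $\psi_i\in\C^{d_i}$, satisfying $H\psi=E\psi$, with no condition on its growth. We put
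\[
y_i=\langle p_i,\psi\rangle,\qquad x_i=\langle q_i,\psi\rangle,\qquad v_i=(y_i,x_{i-1})\in\C^2 .
\]
The equation on the $i$-th cell reads
\begin{equation}\label{e:cell}
(E-B_i)\psi_i=x_{i-1}p_i+y_{i+1}q_i .
\end{equation}
Given $v_i$, this is a linear system for $y_{i+1}$ and the last $d_i-1$ coordinates of $\psi_i$, with determinant $\pm Q_i(E)\neq0$. Thus $v_{i+1}=T_i(E)v_i$ for a $2\times2$ matrix $T_i(E)$. By Cramer's rule, the entries of $Q_iT_i$ are polynomials of degree at most $d_i$.

Pairing \eqref{e:cell} with $\psi_i$ shows that $T_i$ preserves the form $\operatorname{Im}(\bar y_ix_{i-1})$. Hence $|\det T_i|=1$, and $T_i^{-1}$ is conjugate to $T_i^*$ by a fixed unitary matrix. By Cramer's rule and (ii), there is $M_1=M_1(\lambda,M)$ such that
\begin{equation}\label{e:bounds}
\|T_i^{\pm1}\|,\ \Big\|\frac{d}{dE}T_i^{\pm1}\Big\|\leq e^{M_1d_i^2},\qquad \|\psi_i\|\leq e^{M_1d_i^2}\|v_i\|.
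\end{equation}
At a free site, $T_i=\left(\begin{smallmatrix}E-V_i&-1\\1&0\end{smallmatrix}\right)$ and $\|T_i^{\pm1}\|\leq\lambda^4$. For $I=[a,b]$ we write $T_I=T_b\cdots T_a$.

The first lemma converts estimates on solutions into estimates on $\nu_f$.

\begin{lemma}\label{l:solutions}
Let $\Omega\subset[-\lambda^3,\lambda^3]$ be a Borel set and let $h_1,\dots,h_k$ be standard basis vectors. Suppose that every solution with $E\in\Omega$ satisfies $|\langle f,\psi\rangle|^2\leq\delta\sum_j|\langle h_j,\psi\rangle|^2$. Then $\nu_f(\Omega)\leq k\delta$.
\end{lemma}

\begin{proof}
By the spectral theorem, there is a unitary map $h\mapsto(\hat h^{(n)})_n$ onto a space $\bigoplus_nL^2(\rho_n)$ which turns $H$ into multiplication by $E$. Each row of $H$ has finitely many nonzero entries. So, for $\rho_n$-almost every $E$, the numbers $\overline{\hat h^{(n)}(E)}$, with $h$ running over the standard basis, are the coordinates of a solution. Integrate the assumed inequality over $\Omega$ and sum over $n$.
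\end{proof}

Next we show that a window increases the expected logarithm of the norm, whatever matrix follows it.

\begin{lemma}\label{l:window}
Let $P$ be the transfer matrix of a window. For every $v\neq0$ and every matrix $A$ with $|\det A|=1$,
\[
\E\log\|AP^{\pm1}v\|\geq\log\|v\|+\log\lambda .
\]
\end{lemma}

\begin{proof}
At a free site, $T_i^{-1}$ is conjugate to $T_i$ by the exchange of coordinates, so it suffices to treat $P$. Number the sites $1,\dots,21$, put $v_1=v$, and write $v_j=(u_j,u_{j-1})$. Then $u_{j+1}=(E-V_j)u_j-u_{j-1}$.

Call $j$ good if $|u_{j+1}|\geq\frac\lambda2|u_j|$. Given $V_1,\dots,V_{j-1}$, this fails for at most one value of $V_j$. If $j-1$ and $j$ are both good, then
\[
\|v_{j+1}\|\geq\tfrac\lambda3\|v_j\|\geq\lambda^{3/4}\|v_j\|.
\]
In any case $\|v_{j+1}\|\geq\lambda^{-4}\|v_j\|$. For $j\geq2$ we obtain
\[
\E\log\frac{\|v_{j+1}\|}{\|v_j\|}\geq\Big(\frac{19}{20}\cdot\frac34-\frac4{20}\Big)\log\lambda\geq\frac12\log\lambda .
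\]
Summing over $j=2,\dots,19$ and adding the first step gives $\E\log\|v_{20}\|\geq\log\|v\|+5\log\lambda$.

Now fix $V_1,\dots,V_{19}$. If $|u_{20}|\geq\lambda^{-4}\|v_{20}\|$, let $j=20$. Otherwise $|u_{21}|\geq(\frac12-\frac2\lambda)\|v_{20}\|$ for every value of $V_{20}$, and we let $j=21$. In both cases $|u_j|\geq\lambda^{-4}\|v_{20}\|$.

Fix all variables except $V_j$. Two different values of $V_j$ give two vectors $v_{j+1}$ whose determinant has modulus at least $\lambda|u_j|^2$. The corresponding values $\xi,\xi'$ of $APv$ therefore satisfy $\|\xi\|\|\xi'\|\geq|u_j|^2$. Since no value has probability above $1/2$, two copies of $V_j$ can be coupled so that they never agree. Hence the average of $\log\|APv\|$ over $V_j$ is at least $\log|u_j|\geq\log\|v_{20}\|-4\log\lambda$.
\end{proof}

From now on $\ell$ is large and $R=\lambda^{\ell/(2C)}$.

\begin{lemma}\label{l:growth}
There is $c=c(\lambda,C,M)>0$ such that, for all large $\ell$, all intervals $I\subset[-2\ell,2\ell]$ with $\ell$ sites, all $E$ and all unit vectors $v$,
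\[
\Prob\big(\|T_I(E)^{\pm1}v\|\leq R\big)\leq e^{-c\ell}.
\]
\end{lemma}

\begin{proof}
By (iii) and the Cauchy--Schwarz inequality, $I$ meets at least $\ell/C$ sections. So it contains $r\geq\ell/C-2$ windows, and
\[
T_I=A_rP_r\cdots A_1P_1A_0,
\]
where the $P_j$ belong to these windows. Condition on the variables outside the windows, so that the $A_j$ are fixed.

Let $L_j$ be the sum of $M_1d_i^2$ over the sites contributing to $A_jP_j$ (to $A_0$, if $j=0$). These sets of sites are disjoint and each meets at most two sections. Hence $\sum_jL_j^2\leq2M_1^2C\ell$. Applying $A_jP_j$ changes the logarithm of the norm by at most $L_j$ in absolute value. By Lemma~\ref{l:window}, the conditional expectation of this change, given $P_1,\dots,P_{j-1}$, is at least $\log\lambda$.

The factor $A_0$ costs at most $L_0=O(\sqrt\ell)$. Thus $\|T_Iv\|\leq R$ forces the sum of the centered increments to be below $-\ell\log\lambda/(4C)$, and Azuma's inequality gives the claim. For $T_I^{-1}$ we read the product in the opposite direction.
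\end{proof}

\begin{proof}[Proof of Theorem \ref{t:chain}]
(1.) Fix $E$ and let $T_+=T_{[0,\ell-1]}$ and $T_-=T_{[-\ell,-1]}^{-1}$. These matrices are independent. Let $w_\pm$ be a unit vector, chosen as a function of $T_\pm$, which minimizes $\|T_\pm w\|$. By Lemma~\ref{l:growth}, with probability at least $1-2e^{-c\ell}$,
\begin{equation}\label{e:event}
\|T_+w_-\|\geq R\quad\text{and}\quad\|T_-w_+\|\geq R.
\end{equation}
Suppose that this holds and that $\|T_-\|\geq\|T_+\|$, the other case being symmetric. Write $v=\beta w_-+\beta'w_-^\perp$ with $w_-^\perp$ a unit vector orthogonal to $w_-$. Then
\[
\|T_-v\|\geq|\beta'|\|T_-\|\geq|\beta'|R,\qquad
\|T_+v\|\geq|\beta|R-|\beta'|\|T_+\|\geq|\beta|R-\|T_-v\|.
\]
Hence $\|T_+v\|+\|T_-v\|\geq R\|v\|/2$ for all $v$.

By \eqref{e:bounds} and (iii), the derivatives of $T_\pm$ are bounded by $\ell e^{M_1C\ell}$. So the last inequality persists, with $R/4$ in place of $R/2$, on the interval $J$ of energies within $e^{-(M_1C+1)\ell}$ of $E$. Every solution with energy in $J$ therefore satisfies
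\[
|\langle f,\psi\rangle|\leq e^{M_1d_0^2}\|v_0\|\leq4e^{M_1d_0^2}R^{-1}\big(\|v_\ell\|+\|v_{-\ell}\|\big).
\]
Lemma~\ref{l:solutions} gives $\nu_f(J)=O(R^{-2})$ on the event \eqref{e:event}. Thus $\E\nu_f(J)=O(e^{-c\ell}+\lambda^{-\ell/C})$, uniformly in $E$. This proves the claim with
\[
\alpha=\frac{\min\{1,\,c,\,C^{-1}\log\lambda\}}{M_1C+1}.
\]

(2.) Let $\delta=R^{-1/3}=\lambda^{-\ell/(6C)}$, let $U_\ell$ be the open $\delta$-neighborhood of $Z_{C\ell}$, and let $Z=\limsup U_\ell$. Since $U_\ell$ is a union of at most $e^{C^2\ell}$ intervals of length $2\delta$, the dimension of $Z$ is at most $6C^3/\log\lambda$. By Fatou's lemma, it suffices to prove that $\E\nu_f(\R\setminus U_\ell)\to0$.

We first pass from one energy to all energies by comparing two independent intervals, a device from localization theory (compare \cite{ETV}). For $I$ as in Lemma~\ref{l:growth}, let
\[
\Omega_I=\{E\in[-\lambda^3,\lambda^3]:\ \|T_I(E)(1,0)\|\leq R\}.
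\]
This set is given by a polynomial inequality of degree at most $2C\ell$, so it consists of $O(\ell)$ closed intervals. If two such sets meet, then the left endpoint of a component of one of them lies in the other. For disjoint $I,I'$, independence and Lemma~\ref{l:growth} therefore give
\[
\Prob(\Omega_I\cap\Omega_{I'}\neq\emptyset)=O(\ell e^{-c\ell}).
\]
So, with probability tending to one,
\begin{equation}\label{e:disjoint}
\Omega_{[-2\ell,-\ell-1]}\cap\Omega_{[-\ell,-1]}=\emptyset=\Omega_{[1,\ell]}\cap\Omega_{[\ell+1,2\ell]} .
\end{equation}

Assume \eqref{e:disjoint} and let $E\notin U_\ell$. By (iii) and (iv), $G_I=(E-H_I)^{-1}$ has norm at most $1/\delta$ for all $I\subset[-2\ell,2\ell]$. Let $I=[a,b]$ be one of the four intervals in \eqref{e:disjoint}, with $E\notin\Omega_I$. The solution with $v_a=(1,0)$ equals $y_{b+1}G_Iq_b$ on $I$. Hence $1=y_{b+1}\langle p_a,G_Iq_b\rangle$ and $R\leq\|v_{b+1}\|\leq2|y_{b+1}|/\delta$. It follows that
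\begin{equation}\label{e:green}
|\langle p_a,G_Iq_b\rangle|\leq\frac2{\delta R}=2\delta^2 .
\end{equation}

Choose such an interval $I_-=[a,b']$ to the left of $0$ and such an interval $I_+=[a',b]$ to the right. Let $\phi=G_{[a,b]}f$. On $I_+$ we have $\phi=\langle q_{a'-1},\phi\rangle G_{I_+}p_{a'}$, so \eqref{e:green} gives $|\langle q_b,\phi\rangle|\leq2\delta^2\|\phi\|\leq2\delta$. In the same way, $|\langle p_a,\phi\rangle|\leq2\delta$. For every solution,
\[
|\langle f,\psi\rangle|=|\langle\phi,\,x_{a-1}p_a+y_{b+1}q_b\rangle|\leq2\delta\big(|x_{a-1}|+|y_{b+1}|\big).
\]
There are only two possible values of $a$ and two of $b$. Lemma~\ref{l:solutions} now yields $\nu_f(\R\setminus U_\ell)\leq32\delta^2$ on the event \eqref{e:disjoint}, which completes the proof.
\end{proof}

\section{Groups of Baumslag type and their products}\label{s:groups}

We first describe the group $\Gamma$ and its Fourier transform. We then choose the generating set, and finally turn to direct products.

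\subsection{The group}

The potential of our chains will come from a quadratic form. Let $n$ be a large integer, and put $\lambda=2^{n-5}$ and $m=2000$. On $\F_2^{2n}$ let $F(y)=y_1y_2+\dots+y_{2n-1}y_{2n}$. Since $\sum_y(-1)^{F(y)+\xi\cdot y}=2^n(-1)^{F(\xi)}$, we have
\[
\sum_{F(y)=1}(-1)^{\xi\cdot y}=\begin{cases}2^{2n-1}-2^{n-1},&\xi=0,\\-2^{n-1}(-1)^{F(\xi)},&\xi\neq0.\end{cases}
\]
In particular, no nontrivial character is trivial on $\{F=1\}$, so this set generates $\F_2^{2n}$.

Let $Y=(\F_2^{2n})^m$ and let $Y_*$ be the union of the copies of $\{F=1\}$ in the $m$ factors. For a character $\xi$ of $Y$, put
\[
V(\xi)=\frac1{32}\sum_{y\in Y_*}\xi(y).
\]
This function takes at most $3^m$ values. They are integers, congruent to each other modulo $\lambda$, and of modulus at most $32m\lambda^2$. If $\xi$ is uniformly distributed, then $2V/\lambda$ converges in total variation to a sum of $m$ independent fair signs as $n\to\infty$. Since $2^{-m}\binom m{m/2}<1/40$, each value has probability at most $1/40$ for large $n$.

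Let $U=\langle z\rangle\times\langle b\rangle\times Y$, where $z$ has order $4$ and $b$ has order $2$. Let $\sigma$ be the involutive automorphism of $U$ which fixes $z$ and $Y$ pointwise and maps $b$ to $z^2b$. Set
\[
\mathcal M=U\otimes_\Z\Z[x^{\pm1},(1+x)^{-1}],
\]
and let the generators $t=(1,0)$ and $s=(0,1)$ of $\Z^2$ act on $\mathcal M$ by multiplication by $x$ and $1+x$. With $K=(\Z/5\Z)^{800}$, define
\[
\Gamma=\big(\mathcal M\rtimes(\Z^2\times\langle\sigma\rangle)\big)\times K .
\]

\begin{lemma}\label{l:fp}
The group $\Gamma$ is metabelian and finitely presented.
\end{lemma}

\begin{proof}
The first claim is clear. For the second it suffices to treat the finite index subgroup $\mathcal M\rtimes\Z^2$, and we recall Baumslag's argument \cite{Ba}. Write $u_i=t^iut^{-i}$. Consider the group generated by $U,s,t$, subject to the relations of $U$ and to
\[
[s,t]=1,\qquad sus^{-1}=u_0u_1,\qquad[u_0,u'_1]=1\qquad(u,u'\in U).
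\]
Suppose that $u_i$ and $u'_j$ always commute when $|i-j|\leq k$. Conjugating $[u_0,u'_k]=1$ by $s$ gives $[u_0u_1,u'_ku'_{k+1}]=1$, and hence $[u_0,u'_{k+1}]=1$. So the $u_i$ generate an abelian group, which conjugation by $s$ maps into itself. The normal closure of $U$ is thus abelian, and it is a quotient of $\mathcal M$. As the relations hold in $\mathcal M\rtimes\Z^2$, they present this group.
\end{proof}

Let $\omega$ and $\chi$ be independent Haar distributed characters of $\mathcal M$ and $K$. For $v\in\Z^2$, define a character of $U$ by $\omega_v(u)=\omega(vuv^{-1})$, and define $\eta(v)\in\F_2$ by $\omega_v(z^2)=(-1)^{\eta(v)}$. Then
\begin{equation}\label{e:pascal}
\omega_{v+s}=\omega_v\,\omega_{v+t},\qquad\eta(v+s)=\eta(v)+\eta(v+t).
\end{equation}
So $\eta$ is Ledrappier's random field \cite{Le}. Since $U\otimes\Z[x^{\pm1}]$ embeds in $\mathcal M$, the $\omega_v$ along any one row $\Z\times\{j\}$ are independent and uniformly distributed. The parts of $\omega$ coming from $\langle z,b\rangle$ and from $Y$ are independent of each other.

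Let $\pi$ be the representation of $\Gamma$ induced from the character $(\omega,\chi)$ of $\mathcal M\times K$. It acts on $\ell^2(\Z^2\times\langle\sigma\rangle)$. In the basis $\delta_v^\pm=(\delta_{(v,1)}\pm\delta_{(v,\sigma)})/\sqrt2$, the group $K$ acts by $\chi$, and
\begin{gather*}
\pi(g)\delta^\pm_{v+g}=\delta_v^\pm\quad(g\in\Z^2),\qquad\pi(\sigma)\delta_v^\pm=\pm\delta_v^\pm,\\
\pi(u)\delta_v^\pm=\omega_v(u)\delta_v^\pm\quad(u\in\langle z\rangle\times Y),\qquad
\pi(b)\delta_v^\pm=\begin{cases}\omega_v(b)\delta_v^\pm,&\eta(v)=0,\\ \omega_v(b)\delta_v^\mp,&\eta(v)=1.\end{cases}
\end{gather*}
We refer to the pairs $(v,\pm)$ as \emph{vertices}. For a finite set $S\subset\Gamma$, write $\pi(S)=\sum_{g\in S}\pi(g)$. The expectation of $\frac12\sum_\pm\langle\delta_0^\pm,\pi(g)\delta_0^\pm\rangle$ is $1$ for $g=1$ and $0$ otherwise. Comparing moments, we get
\begin{equation}\label{e:average}
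\mu_S=\tfrac12\,\E\big(\nu^++\nu^-\big),
\end{equation}
where $\nu^\pm$ is the spectral measure of $\pi(S)$ at $\delta_0^\pm$.

A \emph{run} is a maximal horizontal segment on which $\eta$ is constant. Almost surely all runs are finite. Let $w_1,\dots,w_k$ be a run, listed from left to right. If $k\geq2$, then by \eqref{e:pascal} the sites $w_1+s,\dots,w_{k-1}+s$ form a run of zeros, which we call its \emph{child}. Conversely, every run of zeros is the child of exactly one run, its \emph{parent}.

Passing repeatedly to the parent, we almost surely reach a run of ones. Indeed, the left endpoint stays in its column, the length grows, and $h$ prescribed sites of a row all carry zeros with probability $2^{-h}$. Thus $\Z^2$ is partitioned into finite \emph{triangles}. Each consists of a run of ones, its \emph{base}, and the descendants of this run. By \eqref{e:pascal}, the $\omega_v$ on a triangle are determined by those on its base.

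\subsection{Decomposition into chains}

We shall join the vertices $(v,-)$ along the rows, and insert the vertices $(v,+)$ of each triangle into the row of its base. Local rules of this kind were encoded in group ring elements by Austin \cite{Au} and Grabowski \cite{Gr}. Here we have two additional constraints: the coefficients must be $0$ or $1$, and the support must generate the group.

For every run $w_1,\dots,w_k$, put $w_*=w_{\min(2,k)}$ and draw the following labeled arrows.
\begin{itemize}
\item[(a)] For $2\leq i\leq k-1$, an arrow from $(w_i,+)$ to $(w_{\min(i+2,k)},+)$. Its label is $t^2$ if $i\leq k-2$, and $t$ otherwise.
\item[(b)] If $k\geq2$, an arrow from $(w_1,+)$ to $(w_1+s,+)$ with label $s$.
\item[(c)] For a run of zeros, an arrow from $(w_*,+)$ to $(w_*+t-s,+)$ with label $ts^{-1}$. For a run of ones, an arrow from $(w_*,+)$ to $(w_1+t,-)$, with label $bt$ if $k=1$ and $b$ otherwise.
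\item[(d)] An arrow from $(w_i,-)$ to $(w_i+t,-)$ with label $t$, except when $i=1$ and the run consists of ones. In that case, an arrow from $(w_1,-)$ to $(w_1,+)$ with label $b$.
\item[(e)] For a run of ones with $k\geq2$, three arrows from $(w_1,-)$ to $(w_2,+)$, with labels $bt$, $bt$ and $zbt$.
\end{itemize}
If an arrow has label $\gamma$, then $\pi(\gamma)$ maps the basis vector at its target to a unimodular multiple of the one at its source.

For $v\in\Z^2$, let the \emph{cell} of $v$ consist of $(v,-)$ and, if $v$ is the first site of a base, of all $(w,+)$ with $w$ in the corresponding triangle. The cells partition the set of vertices.

\begin{lemma}\label{l:path}
Disregarding orientation, the arrows (a)--(d) form disjoint two-sided infinite paths, one for each row. The path of a row passes through the cells of its sites in order. It enters the cell of $v$ at $(v,-)$ and visits all vertices of that cell. The arrows (e) lead from the first to the last vertex of a cell.
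\end{lemma}

\begin{proof}
Only cells containing a triangle need consideration. By (d), the path goes from $(w_1,-)$ to $(w_1,+)$ in the base. By (b), it climbs the left side of the triangle to the top run, which has length one.

It then descends one run at a time. In a run of length $k\geq3$, the arrows (a) form the path $w_3,w_5,\dots,w_4,w_2$, which goes right along the odd sites and returns along the even ones. The arrow (c) from a run of zeros ends at the site $w_3$ of the parent, or at $w_2$ if the parent has length two. So the descent visits all remaining sites and ends at the site $w_*$ of the base. From there, (c) leads to the next cell.
\end{proof}

Let $X\cong(\Z/2\Z)^6$ be the subgroup generated by $\sigma$ and the elements $t^iz^2t^{-i}$, $|i|\leq2$. It acts on $\delta_v^\pm$ by a character, which we call the \emph{pattern} of $(v,\pm)$. The pattern records the sign and the values $\eta(v+it)$, $|i|\leq2$. By inspection of (a)--(e), it determines the labels of the arrows leaving the vertex.

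The arrows are therefore described by a deterministic list of \emph{rules} $(\varphi,\gamma)$, with repetitions allowed. Such a rule says that an arrow with label $\gamma$ leaves every vertex of pattern $\varphi$. There are at most $4\cdot64$ rules. Assign to each rule three standard generators $\kappa_1,\kappa_2,\kappa_3$ of $K$, using no generator twice, and form the set
\[
(\ker\varphi)\gamma\kappa_1\ \cup\ X\gamma\kappa_2\ \cup\ X\gamma\kappa_3 .
\]
Let $S_{\tsc}$ be the union of all these sets, their inverses, $Y_*$ and $K\setminus\{1\}$. The union is disjoint, as one sees from the components in $K$ and the fact that no label lies in $X$. The subgroup generated by $S_\tsc$ contains $K$, $Y$, $X$ and all labels, so it is $\Gamma$.

Let $\Pi_\varphi$ be the projection onto the vertices of pattern $\varphi$, and write $\Pi_1$ in the case of the trivial character. Then $\pi(X)=64\Pi_1$ and $\pi(\ker\varphi)=32(\Pi_\varphi+\Pi_1)$. Hence
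\begin{equation}\label{e:affine}
\pi(S_\tsc)=32H+c_\chi,\qquad c_\chi=\sum_{\kappa\in K\setminus\{1\}}\chi(\kappa)\in\{-1,\#K-1\},
\end{equation}
where
\begin{equation}\label{e:H}
H=V+W+W^*,\qquad W=\sum_{\text{rules}}\Big(\chi(\kappa_1)\Pi_\varphi+\big(\chi(\kappa_1)+2\chi(\kappa_2)+2\chi(\kappa_3)\big)\Pi_1\Big)\pi(\gamma).
\end{equation}
Here $V$ multiplies $\delta_v^\pm$ by $V(\omega_v|_Y)$.

The first term of each summand in $W$ puts unimodular weights on the arrows. We call the second term the \emph{correction}. It joins $(v,+)$ to $(v+g,+)$, where $g\in\{0,t,2t,s,t-s\}$, and only when $\eta$ vanishes at $v+it$ for $|i|\leq2$. In this situation $v+g$ lies in the run of $v$, in its child or in its parent. So the corrections stay inside the cells.

By Lemma~\ref{l:path}, $H$ is a direct sum over the rows. In each summand, consecutive cells are joined by a single entry of modulus one. Multiplying the basis vectors of each cell by a common phase, we make these entries equal to $1$ without changing the matrices $B_i$ of the cells. Thus \emph{each summand is a chain}, with the basis of each cell ordered along the path.

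The entries in \eqref{e:H} lie in $\Z[\zeta]$, where $\zeta=e^{2\pi i/20}$. For large $n$, the absolute values in any row of $H$, or of a Galois conjugate of $H$, sum to at most $32m\lambda^2+O(1)\leq\lambda^3$.

Because of the corrections, the $B_i$ need not be tridiagonal, and it is not clear that a cell transmits at every energy. The arrows (e) and the group $K$ were chosen to ensure that it does.

\begin{lemma}\label{l:transmission}
There is $M=M(\lambda)$ such that every cell satisfies condition (ii) of Definition~\ref{d:chain}.
\end{lemma}

\begin{proof}
Let $B$ be the matrix of a cell, $d$ its size and $Q$ its polynomial. If $d\leq2$, then $|Q|=1$. Otherwise the base $w_1,\dots,w_k$ has $k\geq2$, and by (e),
\[
B_{1d}=\pm\big(\chi_1+\chi_2+\chi_3\,\omega_{w_1}(z)\big),
\]
where the $\chi_j$ are fifth roots of unity. Since $\eta(w_1)=1$, we have $\omega_{w_1}(z)=\pm\sqrt{-1}$.

There are two ring homomorphisms $\Z[\zeta]\to\F_5$. They send the fifth roots of unity to $1$, and $\sqrt{-1}$ to $2$ and $-2$, respectively. Let $\theta$ be the one with $\theta(\omega_{w_1}(z))=-2$. Then
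\[
\theta(B_{1d})=0,\qquad\theta(\overline{B_{1d}})=\pm4\neq0 .
\]
Since $1+2+2=5$, the map $\theta$ also annihilates all corrections and their complex conjugates. Consequently $\theta(B_{ij})=0$ for $j>i+1$, while $\theta(B_{i,i+1})\neq0$. The matrix defining $Q$ becomes triangular under $\theta$, and so $\theta(Q)$ is a nonzero constant.

Over $\C$, the polynomial $Q$ has degree $d-2$ and leading coefficient $\pm B_{1d}$. Let $\bar Q$ be the polynomial with the conjugate coefficients. Then $\theta(\bar Q)$ still has degree $d-2$. Applying $\theta$ to the Sylvester determinant, we see that the resultant $\mathcal R$ of $Q$ and $\bar Q$ has $\theta(\mathcal R)\neq0$. In particular, $\mathcal R\neq0$.

In the remaining estimates, constants depend only on $\lambda$. By the bound on the row sums, the coefficients of $Q$ and their Galois conjugates are at most $e^{O(d)}$ in modulus. So all minors of the Sylvester matrix, and their conjugates, are at most $e^{O(d^2)}$. The product of the eight conjugates of $\mathcal R$ is a nonzero integer, which gives $|\mathcal R|\geq e^{-O(d^2)}$.

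Finally, $\mathcal R=P_1Q+P_2\bar Q$, where $P_1,P_2$ have degree less than $d$ and their coefficients are such minors, up to sign. For real $E$ we have $|\bar Q(E)|=|Q(E)|$. Hence $|\mathcal R|\leq e^{O(d^2)}|Q(E)|$ on $[-\lambda^3,\lambda^3]$.
\end{proof}

\begin{proposition}\label{p:measure}
For large $n$, the measure $\mu_{S_\tsc}$ is carried by a set of Hausdorff dimension $O(1/n)$. Moreover, there is $\alpha\in(0,1]$ such that $\mu_{S_\tsc}$ is a countable convex combination of compactly supported probability measures $\mu_j$ with $\sup_J|J|^{-\alpha}\mu_j(J)<\infty$.
\end{proposition}

\begin{proof}
Let $f$ be $\delta_0^+$ or $\delta_0^-$. Condition on $\chi$ and on the part of $\omega$ coming from $\langle z,b\rangle$. This determines $\eta$, and thus the row whose chain contains $f$. Number its cells so that $f$ lies in the cell at $0$. Declare the sites of this row with $\eta(v)=0$ to be free, and condition also on $\omega_v|_Y$ at its other sites.

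The triangles of the chain are determined by their bases, so all cells at sites that are not free are now fixed. At the free sites the cells are the numbers $V(\omega_v|_Y)$, with $\omega_v|_Y$ independent and uniform. We check that, for almost every value of the conditioned data, this random chain is admissible, with $C$ independent of $n$.

Condition (i) has been verified above, and (ii) is Lemma~\ref{l:transmission}.

For (iii), recall that $\eta$ is a sequence of independent fair bits along each row. The lengths of runs and of sections have exponential tails, and a base of length $k$ gives a cell of size $1+k(k+1)/2$. Thus, for a fixed row and a fixed origin, $\E D_i^2<\infty$. The ergodic theorem for the shift by $21$ gives (iii) almost surely, with an absolute constant. There are only countably many choices of row and origin.

For (iv), note that each row of $H$ has a bounded number of nonzero entries, in positions restricted by the sizes of the cells. These entries lie in a deterministic set whose cardinality is bounded independently of $n$, because $V$ takes at most $3^m$ values. There are at most $2^d$ sequences of cell sizes with sum at most $d$. Hence, over all $\omega$ and $\chi$, there are only $e^{O(d)}$ matrices $H_I$ of size at most $d$. We let $Z_d$ be the set of all their eigenvalues.

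Theorem~\ref{t:chain} therefore applies, with the same $\alpha$ and the same $Z$, to almost all of the conditional expectations of $\nu_f$. By \eqref{e:average} and \eqref{e:affine}, $\mu_{S_\tsc}$ is carried by two affine images of $Z$, of dimension at most $6C^3/\log\lambda=O(1/n)$. For the second claim, partition the conditioned data according to the integer part of the supremum in Theorem~\ref{t:chain}(1.), and average over each part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sc}]
By Lemma~\ref{l:fp} and Proposition~\ref{p:measure}, the group $\Gamma$ and the set $S_\tsc$ have the required properties once $n$ is large.

For the last statement, choose distinct standard generators $\kappa_\gamma$ of $K$ for $\gamma\in\{t,s,b,z\}$. Let $S_\tpp$ be the union of the sets $X\gamma\kappa_\gamma$, their inverses, $Y_*$ and $K\setminus\{1\}$. This set generates $\Gamma$. The off-diagonal entries of $\pi(S_\tpp)$ come from multiples of $\Pi_1\pi(\gamma)$ and their adjoints, and these stay inside the triangles. So $\pi(S_\tpp)$ is almost surely a direct sum of finite matrices over $\Z[\zeta]$. By \eqref{e:average}, $\mu_{S_\tpp}$ is carried by the countable set of algebraic numbers.
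\end{proof}

\subsection{Direct products}

We use the following sharpening of a theorem of Bourgain \cite{Bou}.

\begin{theorem}[Orponen, de Saxc\'e and Shmerkin \cite{OSS}]\label{t:OSS}
Let $\beta\in(0,1]$ and let $N_1$ be an integer with $N_1\beta>1$. There is $\tau=\tau(N_1,\beta)>0$ with the following property. If $\mu_1,\dots,\mu_{N_1}$ are compactly supported probability measures on $\R$ with $\iint|x-y|^{-\beta}\,d\mu_j(x)\,d\mu_j(y)<\infty$ for all $j$, then
\[
\int e^{-2\pi i\xi x_1\cdots x_{N_1}}\,d\mu_1(x_1)\cdots d\mu_{N_1}(x_{N_1})=O(|\xi|^{-\tau}),\qquad|\xi|\to\infty .
\]
\end{theorem}

Both sums and products can be realized by generating sets. Let $S,S'$ be generating sets of $G,G'$, and let $E,E'$ be independent random variables with laws $\mu_S,\mu_{S'}$. The sets
\[
(S\times\{1\})\cup(\{1\}\times S')\qquad\text{and}\qquad\big((S\cup\{1\})\times(S'\cup\{1\})\big)\setminus\{(1,1)\}
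\]
generate $G\times G'$. They give the Cartesian and the strong product of the Cayley graphs. Their spectral measures are the laws of $E+E'$ and of $(1+E)(1+E')-1$, respectively.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $n$ so large that $\mu_{S_\tsc}$ is singular continuous, and let $\alpha$ and $\mu_j$ be as in Proposition~\ref{p:measure}. All translates of the $\mu_j$ satisfy the hypothesis of Theorem~\ref{t:OSS} with $\beta=\alpha/2$. Choose integers $N_1>1/\beta$ and $N_2>1/\tau(N_1,\beta)$, and let $N=N_1N_2$.

Taking strong products and then Cartesian products, we obtain a generating set of $\Gamma^N$ whose spectral measure is the law of
\[
\sum_{k=1}^{N_2}\Big(\prod_{i=1}^{N_1}(1+E_{ik})-1\Big),
\]
where the $E_{ik}$ are independent with law $\mu_{S_\tsc}$. Expand the law of each $E_{ik}$ in terms of the $\mu_j$. This writes the spectral measure as a countable convex combination of measures whose Fourier transforms are $O(|\xi|^{-N_2\tau})$, and hence integrable. So it is absolutely continuous.

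The group $\Gamma^N$ also has a generating set of type $\{\tpp\}$, namely the Cartesian power of $S_\tpp$.

The spectral measure of the two-element group $\Z_2$ is uniform on $\{\pm1\}$. A Cartesian product with $\Z_2$ therefore preserves the type, while a strong product with $\Z_2$ adds $\tpp$ to it. Thus $G_1=\Gamma\times\Z_2$ has generating sets of types $\{\tpp\}$, $\{\tsc\}$ and $\{\tpp,\tsc\}$. Likewise, $G_2=\Gamma^N\times\Z_2$ has generating sets of types $\{\tpp\}$, $\{\tac\}$ and $\{\tpp,\tac\}$.

Let $G=G_1\times G_2$, which is finitely presented and metabelian. Convolution with a pure point measure preserves the type, and convolution with an absolutely continuous measure gives an absolutely continuous one. Hence the Cartesian products have the types in the following table, where the rows refer to $G_1$ and the columns to $G_2$.
\[
\begin{array}{c|ccc}
 &\{\tpp\}&\{\tac\}&\{\tpp,\tac\}\\ \hline
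\{\tpp\}&\{\tpp\}&\{\tac\}&\{\tpp,\tac\}\\
\{\tsc\}&\{\tsc\}&\{\tac\}&\{\tsc,\tac\}\\
\{\tpp,\tsc\}&\{\tpp,\tsc\}&\{\tac\}&\{\tpp,\tsc,\tac\}
\end{array}
\]
All seven types appear.
\end{proof}

\end{document}
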